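\documentclass[11pt,a4paper]{article}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{Vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Unique ergodicity of the strong foliations of discretized Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
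We prove that the strong stable and unstable foliations of a discretized Anosov flow are uniquely ergodic whenever the center flow is transitive and is not a suspension. In particular, the unique ergodicity of the horospherical foliations in negative curvature persists under every $C^1$-small perturbation of the time-one map of the geodesic flow. We obtain the same conclusion for every partially hyperbolic diffeomorphism of a three-dimensional nilmanifold other than the torus. No assumption of minimality, of accessibility or on the center exponents is made.
\end{abstract}

\section{Introduction}

The horocycles of a compact hyperbolic surface are the strong unstable leaves of the time-one map of its geodesic flow. H.~Furstenberg showed in 1973 that they carry a single invariant probability measure \cite{Fur73}. B.~Marcus treated variable negative curvature \cite{Mar75}, and R.~Bowen and Marcus the strong foliations of all mixing Anosov flows \cite{BM77}. More recently, S.~Burniol Clotet extended the result to surfaces on which the geodesic flow is not uniformly hyperbolic \cite{BC21,BC22}. Hyperbolicity can be lost in another way, by perturbing the time-one map as a diffeomorphism. The strong foliations survive, but they are no longer preserved by a flow. In this article we show that they remain uniquely ergodic.

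A foliation is \emph{uniquely ergodic} if it has a nonzero transverse measure invariant by holonomy, and this measure is unique up to a constant factor. A partially hyperbolic $C^1$ diffeomorphism $f$ of a closed connected manifold is a \emph{discretized Anosov flow} if its center bundle has dimension one and $f(x)=\varphi_{\tau(x)}(x)$, where $\varphi$ is a flow along a center foliation and $\tau$ is continuous and positive (see Section \ref{s:geometry}). Every diffeomorphism $C^1$-close to the time-one map of an Anosov flow is of this kind, and its center flow $\varphi$ is orbit equivalent to the original flow \cite{HPS77}.

\begin{theoremalpha}\label{A}
Let $f$ be a discretized Anosov flow whose center flow is transitive and is not orbit equivalent to a suspension. Then the strong stable and the strong unstable foliations of $f$ are uniquely ergodic.
\end{theoremalpha}

The theorem holds in any dimension. It applies to a whole $C^1$-neighborhood of the time-one map of the geodesic flow of any closed negatively curved manifold. Neither hypothesis can be dropped, as is shown by the time-one map of a suspension with constant roof, or of an Anosov flow with two attractors.

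The other classical example of a uniquely ergodic strong foliation is given by the Heisenberg nilflows \cite{AGH63}. Here we need no hypothesis on the diffeomorphism beyond partial hyperbolicity.

\begin{theoremalpha}\label{B}
Let $f$ be a partially hyperbolic $C^1$ diffeomorphism of a compact three-dimensional nilmanifold other than the torus. Then the strong stable and the strong unstable foliations of $f$ are uniquely ergodic.
\end{theoremalpha}

The earlier results that we know of for partially hyperbolic maps keep some control on the center direction. It is isometric in the work of Carrasco and Rodriguez Hertz \cite{CRH24}. It is contracted on average, for maps that factor over an Anosov automorphism, in the study of transverse measures by Ures, Viana, Yang and Yang \cite{UVYY24}. In Theorem \ref{A} the center may be expanded exponentially along some orbits and contracted along others \cite{BD96}, and the strong foliations need not be minimal \cite{BG10}. Buzzi, Fisher and Tahzibi constructed transverse measures for discretized Anosov flows with minimal strong foliations, and used them to study the measures of maximal entropy \cite{BFT22}. To our knowledge, unique ergodicity was not known on any neighborhood of a time-one map. The closest result is its topological counterpart, due to N.~Guelman and S.~Martinchich. A minimal set of a foliation is a nonempty compact union of leaves in which every leaf is dense.

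\begin{theorem*}\cite{GM22}
Let $f$ be a discretized Anosov flow whose center flow is transitive and is not orbit equivalent to a suspension. Then the strong unstable foliation of $f$ has a unique minimal set.
\end{theorem*}

Our proof resembles in outline that of \cite{BC21}, which builds on an argument of Coud\`ene \cite{Cou09}. In that work the Margulis measures on the horocycles are shown to vary continuously even where hyperbolicity fails, because the set that could make them jump is negligible. The averages renormalized by the dynamics then have continuous limits, and a topological property of the horocycles forces these limits to be constant. The parametrization plays no role, since only the transverse measure matters.

The equicontinuity in \cite{BC21} comes from the fact that distances do not grow along weak stable leaves. This is false for us, and we use the order of the center leaves instead. We attach a family of Margulis-like measures on the stable leaves to \emph{every} transverse measure of the unstable foliation, by taking the mass of center half-lines. A jump of one of these families would produce a cross-section of $\varphi$, so they are all continuous. After renormalization, the ratio of two families reaches both of its extreme values on the minimal set, and hence it is constant. Integrating a transverse measure along center segments goes back to Margulis and is done in \cite{BFT22}. The use of distribution functions and of atoms of maximal mass is inspired by the theory of random walks on the circle and on the line \cite{DKN07,DKNP13}.

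Neither of the two theorems contains the other: all the center leaves are circles in Theorem \ref{B}, and the half-lines have infinite mass. Neither theorem says that the transverse measure has full support.

The article is organized as follows. In Section \ref{s:measures} we construct the measures on the stable leaves and prove their continuity. In Section \ref{s:daf} we prove Theorem \ref{A}, and we deduce the equidistribution of unstable discs and a description of the measures of maximal entropy. Section \ref{s:nil} contains the proof of Theorem \ref{B}.

\section{On the transverse measures and the measures on the stable leaves}\label{s:measures}

We first collect the geometric facts that we need. We then define the measures on the stable leaves, compare them with each other and show that they depend continuously on the leaf.

\subsection{Geometry of discretized Anosov flows}\label{s:geometry}

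Let $M$ be a closed connected manifold. A $C^1$ diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there is an invariant dominated splitting $TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles such that, for some Riemannian metric and some $\lambda<1$,
$$\|Df|_{E^s}\|\le\lambda,\qquad \|Df^{-1}|_{E^u}\|\le\lambda .$$
The bundles $E^s$ and $E^u$ are tangent to the strong foliations $W^s$ and $W^u$. These are continuous foliations whose leaves are $C^1$, complete and diffeomorphic to Euclidean spaces. We write $d^s$ for the distance in a stable leaf, and $B^s(x,R)$ and $B^u(x,R)$ for the open balls in the strong leaves.

In Sections \ref{s:measures} and \ref{s:daf}, $f$ is a discretized Anosov flow. This means that $\dim E^c=1$, that there is a continuous flow $\varphi$ whose orbits form a foliation $W^c$ tangent to $E^c$, and that $f(x)=\varphi_{\tau(x)}(x)$ for a continuous function $\tau>0$. \emph{We always assume that $\varphi$ is transitive.} The map $f^{-1}$ has the same properties for the reversed flow, with stable and unstable objects exchanged.

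Such a map is dynamically coherent \cite{Mart23}: there are invariant foliations $W^{cs}$ and $W^{cu}$, tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$, which intersect along $W^c$ and are subfoliated by $W^s$ and $W^u$ respectively. We multiply the metric by a large constant, so that every ball of radius $10$ lies in a foliation box of each of these foliations, in which the usual local product structure holds.

Put $\tau_k=\sum_{j=0}^{k-1}\tau\circ f^j$, and write $[x,f^kx]$ for the center segment $\varphi_{[0,\tau_k(x)]}(x)$. For a stable leaf $W$, the map
$$\Psi_W:W\times\R\to M,\qquad (y,t)\mapsto\varphi_t(y)$$
is a local homeomorphism into a leaf of $W^{cs}$. The graphs of $0$ and of the functions $\tau_k$ are leaves of the pullback of $W^s$. The map $f$ lifts to
\begin{equation}\label{e:F}
F:W\times\R\to fW\times\R,\qquad F(y,t)=\big(fy,\ t+\tau(\varphi_ty)-\tau(y)\big).
\end{equation}
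In the variable $t$, this is a lift of a homeomorphism of a center leaf, and it moves points a bounded distance. So $F$ is a homeomorphism, increasing in $t$. It sends the graphs of $0$ and $\tau_k$ over $W$ to the graphs of $0$ and $\tau_k$ over $fW$.

\begin{lemma}\label{hit}
There is $T>0$ such that every nonempty compact set saturated by $W^s$, or by $W^u$, meets $\varphi_{(0,T)}(x)$ for every $x\in M$.
\end{lemma}

\begin{proof}
We first check that the closure $K$ of a leaf of $W^{cs}$ is $M$. The unit unstable balls centered on $K$ cover a neighborhood of $K$. A point $x$ of this neighborhood satisfies $d(f^{-n}x,K)\to0$. Since $K$ is $\varphi$-invariant and $\tau$ is bounded, $d(\varphi_{-t}x,K)\to0$ as $t\to+\infty$. By transitivity we can choose $x$ with $\alpha$-limit set $M$, so $K=M$. By compactness, there is $L$ such that every ball of radius $L$ in a leaf of $W^{cs}$ meets every unstable ball of radius $1$.

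By symmetry, it is enough to consider a nonempty compact set $A$ saturated by $W^s$. We claim that the compact set
$$K_k(A)=\bigcup_{a\in f^{-k}A}[a,f^{2k}a]$$
is saturated by $W^s$. Let $p=\varphi_t(a)$ with $a\in f^{-k}A$ and $0\le t\le\tau_{2k}(a)$, and let $q\in W^s(p)$. Since $f^nK_k(A)=K_k(f^nA)$, we may assume that $d^s(p,q)$ is as small as we wish. As $t$ is bounded, a short stable path from $p$ to $q$ then lifts to a path in $W^s(a)\times\R$ starting at $(a,t)$. The lift cannot cross the graphs of $0$ and $\tau_{2k}$, because they are leaves. So $q\in K_k(A)$.

A step of time at most $\min\tau$ along $\varphi$ sends $K_j(A)$ into $K_{j+1}(A)$. Two points at distance at most $L$ in a leaf of $W^{cs}$ are joined by a bounded number of such steps and of stable steps. Hence there is $k$, independent of $A$, such that $K_k(A)$ meets every unstable ball of radius $1$. Applying this to $f^nA$, we see that $K_k(A)$ meets every unstable ball of radius $\lambda^n$. Therefore $K_k(A)=M$, and $T=2k\max\tau+2$ has the required property.
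\end{proof}

A compact set $A$ is a \emph{cross-section} if it meets every orbit of $\varphi$ in bounded time and, for some $\eta>0$, the map $(a,t)\mapsto\varphi_t(a)$ is a homeomorphism from $A\times(-\eta,\eta)$ onto an open set. In that case $\varphi$ is orbit equivalent to the suspension of the first return map to $A$.

\begin{lemma}\label{section}
Let $A$ be a minimal set of $W^s$. If there is $\eta>0$ such that $\varphi_t(A)\cap A=\emptyset$ for $0<t\le\eta$, then $A$ is a cross-section.
\end{lemma}

\begin{proof}
The map $(a,t)\mapsto\varphi_t(a)$ embeds the compact set $A\times[-\eta/2,\eta/2]$. Call $a\in A$ \emph{regular} if $\varphi_{(-\varepsilon,\varepsilon)}(A)$ is a neighborhood of $a$ for every $\varepsilon>0$. It is enough to show that all the points of $A$ are regular.

By Lemma \ref{hit}, finitely many closed sets $\varphi_{[t,t+\eta/4]}(A)$ cover $M$, so one of them has an interior point. After moving it by the flow, we find an open set $O\subset\varphi_{[-\eta/4,\eta/4]}(A)$ that meets $A$. The points of $O\cap A$ are regular, because the inverse of the embedding is continuous.

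Since $A$ is saturated by $W^s$, the local product structure shows that $a$ is regular if and only if the center plaques of $W^{cu}(a)$ that are close to $a$ meet $A$ close to $a$. This property is preserved by stable holonomy between center-unstable plaques, which respects both $A$ and the center plaques. By minimality, every stable leaf in $A$ meets $O$. So every point of $A$ is regular.
\end{proof}

\subsection{Construction of the measures}\label{s:construction}

The leaves of $W^{cs}$ are transversals for $W^u$. A \emph{transverse measure} for $W^u$ is thus a family $\nu$ of Radon measures, one on each leaf of $W^{cs}$, invariant by unstable holonomy. Let $\cT$ be the set of nonzero transverse measures, with the topology of vague convergence on transversals. It is not empty. Indeed, an unstable ball of radius $\lambda^{-n}$ lies in the image by $f^n$ of a ball of radius $1$, so the leaves have polynomial growth and the averaging construction of Plante \cite{Pla75} applies.

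We fix finitely many nonnegative functions, continuous and compactly supported on center-stable plaques, such that every unstable ball of radius $1$ contains a point where one of them is positive. Let $\|\nu\|$ be the sum of their integrals. The $\nu$-measure of any center-stable ball of radius $1$ is at most a constant times $\|\nu\|$, and the set $\cT_1=\{\nu\in\cT:\|\nu\|=1\}$ is compact and metrizable. The support of $\nu$ is a nonempty compact subset of $M$ saturated by $W^u$. The formula $f^*\nu(E)=\nu(fE)$ defines an action on $\cT$, and we abbreviate
$$\nu_n=(f^n)^*\nu .$$

For a stable leaf $W$, let $\hat\nu$ be the pullback of $\nu$ to $W\times\R$ by the local homeomorphism $\Psi_W$.

\begin{definition}
For $\nu\in\cT$ and a Borel subset $P$ of a stable leaf, we put
$$\mu_\nu(P)=\hat\nu\big(P\times[0,+\infty)\big),\qquad \mu^+_\nu(P)=\hat\nu\big(P\times(0,+\infty)\big).$$
\end{definition}

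The difference $\mu_\nu-\mu_\nu^+$ is the restriction of $\nu$ to the stable leaf. To compare different leaves, we call \emph{bump} a nonnegative continuous function $\beta$ on the space of pairs $(x,y)$ with $y\in W^s(x)$ and $d^s(x,y)\le1$, which vanishes where $d^s(x,y)=1$. We write $\beta_x$ for $\beta(x,\cdot)$, extended by zero to $W^s(x)$. The main example is $\chi_x(y)=\max(0,1-d^s(x,y))$, and we set
$$b_\nu(x)=\int\chi_x\dd\mu_\nu,\qquad b^+_\nu(x)=\int\chi_x\dd\mu^+_\nu .$$

\begin{lemma}\label{smooth}
For every bump $\beta$ and every $\theta\in C_c(\R)$, the integral
$$I_{\beta,\theta}(\nu,x)=\int_{W^s(x)\times\R}\beta_x(y)\,\theta(t)\dd\hat\nu(y,t)$$
is a continuous function on $\cT\times M$.
\end{lemma}

\begin{proof}
We identify the stable plaques of the points near $x$ by a foliation chart. With a partition of unity in $(y,t)$, we reduce to an integrand supported in a small open set that the maps $\Psi$ embed in a single foliation box of $W^u$. Sliding along the unstable plaques, we rewrite the integral as the integral against $\nu$ of a function on a fixed center-stable plaque. The embeddings depend continuously on $x$. So this function is continuous, is supported in a fixed compact set, and depends continuously on $x$ for the uniform norm.
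\end{proof}

\begin{proposition}\label{basic}
There are $c,C>0$ such that the following holds for all $\nu\in\cT$ and $x\in M$.
\begin{enumerate}[label=(\roman*)]
\item $\mu_{f^*\nu}(P)=\mu_\nu(fP)$ and $\mu^+_{f^*\nu}(P)=\mu^+_\nu(fP)$ for every $P$.
\item $c\|\nu\|\le b^+_\nu(x)\le\mu_\nu(B^s(x,1))\le C\|\nu\|$, and $\|\nu_n\|\le C\lambda^n\|\nu\|$ for $n\ge0$.
\item For every bump $\beta$, the function $(\nu,x)\mapsto\mu_\nu(\beta_x)$ is upper semicontinuous and the function $(\nu,x)\mapsto\mu^+_\nu(\beta_x)$ is lower semicontinuous.
\item The family $\mu_\nu$ determines $\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Property (i) follows from (\ref{e:F}).

Let $T$ be given by Lemma \ref{hit}, and let $\theta:\R\to[0,1]$ be continuous and positive exactly on $(0,T)$. The support of $\nu$ meets $\varphi_{(0,T)}(x)$, so $I_{\chi,\theta}(\nu,x)>0$. By Lemma \ref{smooth} and compactness, $I_{\chi,\theta}(\nu,x)\ge c\|\nu\|$. This gives the lower bound in (ii). Now choose $N$ with $\tau_N\ge T$, and put
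$$\sigma_\nu(P)=\hat\nu\{(y,t):y\in P,\ 0\le t<\tau_N(y)\}.$$
We have $c\|\nu\|\le\sigma_\nu(B^s(x,1))\le C'\|\nu\|$ for some $C'$, and $\sigma_{f^*\nu}(P)=\sigma_\nu(fP)$. The set $f^{-n}B^s(x,1)$ contains a stable ball of radius $\lambda^{-n}$, and therefore at least $\lambda^{-n}/3$ disjoint balls of radius $1$. Hence
$$C'\|\nu\|\ge\sigma_\nu(B^s(x,1))=\sigma_{\nu_n}(f^{-n}B^s(x,1))\ge\tfrac c3\lambda^{-n}\|\nu_n\| ,$$
which is the last estimate in (ii).

The part of $P\times\R$ where $\tau_{kN}\le t<\tau_{(k+1)N}$ has measure $\sigma_\nu(f^{kN}P)=\sigma_{\nu_{kN}}(P)$. If $P$ is a ball of radius $1$, this is at most a constant times $\lambda^{kN}\|\nu\|$. Summing over $k$ gives the upper bound in (ii). It also shows that $\hat\nu(B^s(x,1)\times[S,+\infty))$ tends to $0$ as $S\to+\infty$, uniformly on $\cT_1\times M$.

The function $\mu^+_\nu(\beta_x)$ is the supremum of the $I_{\beta,\theta}$ with $0\le\theta\le\mathbf 1_{(0,+\infty)}$, so it is lower semicontinuous. The infimum of the $I_{\beta,\theta}$ with $\theta\ge\mathbf 1_{[0,S]}$ is upper semicontinuous, and it converges locally uniformly to $\mu_\nu(\beta_x)$ as $S\to+\infty$. This proves (iii).

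Finally, a small center-stable box is the product of a stable plaque and a center interval. In these coordinates,
$$\nu(P\times[u,u'))=\mu_\nu(P\times\{u\})-\mu_\nu(P\times\{u'\}).$$
These rectangles generate the Borel sets and are stable under intersection, which gives (iv).
\end{proof}

\subsection{Renormalization of the measures}

We call \emph{leaf system} a family $\Delta$ of nonnegative Radon measures, one on each stable leaf, and we put $\Delta_n(P)=\Delta(f^nP)$. An inequality between leaf systems is required to hold on all the leaves. The next lemma turns an estimate on balls of fixed size, for the renormalized systems, into an inequality between measures.

\begin{lemma}\label{compare}
For every $R\ge1$ there is $c_R>0$ with the following property. Let $\nu\in\cT$, let $\Delta$ be a leaf system and let $\varepsilon>0$. Assume that for infinitely many $n\ge0$ we have
$$\Delta_n(B^s(z,R))\ge\varepsilon\|\nu_n\|\qquad\text{for all }z\in M.$$
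Then $\Delta\ge c_R\,\varepsilon\,\mu_\nu$.
\end{lemma}

\begin{proof}
The Riemannian volume of a stable ball of radius $R$ lies between two positive constants $v_-$ and $v_+$. By Proposition \ref{basic}, $\mu_\nu(B^s(z,R))\le C_R\|\nu\|$ for a constant $C_R$ independent of $\nu$ and $z$.

Let $W$ be a stable leaf, and let $\psi,\psi'\in C_c(W)$ be nonnegative, with $\psi'>\psi$ on $\supp\psi$. Since $f$ contracts the stable leaves, for $n$ large and all $z\in f^{-n}W$ we have
$$u_n(z):=\sup_{B^s(z,R)}\psi\circ f^n\le\inf_{B^s(z,R)}\psi'\circ f^n .$$
We take such an $n$ for which the hypothesis also holds. By Fubini's theorem on $f^{-n}W$,
\begin{align*}
v_-\,\mu_\nu(\psi)&\le\int\!\!\int_{B^s(z,R)}\psi\circ f^n\dd\mu_{\nu_n}\dd\vol(z)\le C_R\|\nu_n\|\int u_n\dd\vol,\\
v_+\,\Delta(\psi')&\ge\int\!\!\int_{B^s(z,R)}\psi'\circ f^n\dd\Delta_n\dd\vol(z)\ge\varepsilon\|\nu_n\|\int u_n\dd\vol .
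\end{align*}
Letting $\psi'$ decrease to $\psi$, we obtain the result with $c_R=v_-/(C_Rv_+)$.
\end{proof}

\begin{corollary}\label{zoom}
Let $\nu,\nu'\in\cT$.
\begin{enumerate}[label=(\roman*)]
\item We have $\mu^+_\nu\ge c\,c_1\,\mu_\nu$.
\item The sequence $r_n=\|\nu_n\|/\|\nu'_n\|$, $n\ge0$, is bounded away from $0$ and $+\infty$, and $\mu_\nu\ge a\mu_{\nu'}$ for some $a>0$.
\item Let $\Delta$ be a leaf system such that $\Delta\ge\varepsilon\mu_\nu$ holds for no $\varepsilon>0$. Then there are $z_n\in M$ and $R_n\to+\infty$ such that $\Delta_n(B^s(z_n,R_n))/\|\nu_n\|\to0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $\Delta=\mu^+_\nu$, Proposition \ref{basic} gives $\Delta_n(B^s(z,1))\ge c\|\nu_n\|=cr_n\|\nu'_n\|$. Lemma \ref{compare} then gives (i). It also gives $\mu^+_\nu\ge c\,c_1r\,\mu_{\nu'}$ for every $r<\limsup r_n$. Since $\mu^+_\nu$ is locally finite and $\mu_{\nu'}\neq0$, the sequence $r_n$ is bounded. By symmetry so is $1/r_n$, and (ii) follows.

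In case (iii), Lemma \ref{compare} shows that $\inf_z\Delta_n(B^s(z,R))/\|\nu_n\|$ tends to $0$ for each fixed $R$. It is enough to let $R_n$ grow slowly.
\end{proof}

\subsection{Continuity of the measures on the stable leaves}

In \cite{BC21}, the continuity of the measures on the horocycles rests on the fact that the boundary measure charges neither points nor the endpoints of singular geodesics. For us, the sets that must be negligible are the stable leaves themselves.

\begin{proposition}\label{continuity}
Assume that no minimal set of $W^s$ is a cross-section. Then $\mu^+_\nu=\mu_\nu$ for every $\nu\in\cT$. Consequently, for every bump $\beta$, the function $(\nu,x)\mapsto\mu_\nu(\beta_x)$ is continuous on $\cT\times M$.
\end{proposition}

\begin{proof}
Let $a(\nu)$ be the largest number such that $\mu^+_\nu\ge a(\nu)\mu_\nu$, and let $a=\inf_{\cT}a(\nu)$. By Corollary \ref{zoom}(i), $0<a\le1$. We assume that $a<1$ and we look for a cross-section.

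\textbf{A minimal set on which the jump is largest.} Choose $\nu^j\in\cT$ with $a_j=a(\nu^j)\to a$. Corollary \ref{zoom}(iii) applies to the leaf system $\mu^+_{\nu^j}-a_j\mu_{\nu^j}$. After replacing $\nu^j$ by a normalized iterate, which does not change $a_j$, we may assume that $\nu^j\in\cT_1$ and that there is $z_j\in M$ with
$$(\mu^+_{\nu^j}-a_j\mu_{\nu^j})(B^s(z_j,j))\le1/j .$$
We pass to a subsequence such that $\nu^j\to\nu\in\cT_1$ and $z_j\to z$. Every $y\in W^s(z)$ is a limit of points $y_j\in W^s(z_j)$ with $d^s(y_j,z_j)$ bounded. By Proposition \ref{basic}(iii),
$$b^+_\nu(y)-a\,b_\nu(y)\le\liminf_j\big(b^+_{\nu^j}(y_j)-a_jb_{\nu^j}(y_j)\big)=0 .$$
The left hand side is lower semicontinuous in $y$, so the inequality extends to the closure of $W^s(z)$. This closure contains a minimal set $A$ of $W^s$. Thus
\begin{equation}\label{e:jump}
b^+_\nu\le a\,b_\nu\ \text{ on }A,\qquad b^+_\nu\ge a\,b_\nu>0\ \text{ on }M.
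\end{equation}

\textbf{Monotonicity along the center.} Let $y\in M$ and let $t>0$ be small. The ball $B^s(\varphi_ty,1)$ is the image by $\Psi$ of a graph over a subset of $B^s(y,2)$. This graph lies in $\{t>0\}$, because distinct stable plaques are disjoint. So the closed center half-lines issued from this ball are contained in open half-lines issued from $B^s(y,2)$. The function $\chi_{\varphi_ty}$, transported along the center plaques, converges to $\chi_y$ as $t\to0$, uniformly and uniformly in $y$. Therefore
\begin{equation}\label{e:mono}
b_\nu(\varphi_ty)\le b^+_\nu(y)+o(1)\qquad\text{as }t\to0^+,\text{ uniformly in }y .
\end{equation}

\textbf{Two largest jumps cannot merge.} Suppose that there are $y_j\in A$ and $t_j\to0^+$ with $y'_j=\varphi_{t_j}y_j\in A$. We may assume that $y_j$, and hence $y'_j$, converges to a point $y$. By semicontinuity, (\ref{e:jump}) and (\ref{e:mono}),
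\begin{align*}
b^+_\nu(y)&\le\liminf b^+_\nu(y'_j)\le a\limsup b_\nu(y'_j)\le a\limsup b^+_\nu(y_j)\\
&\le a^2\limsup b_\nu(y_j)\le a^2b_\nu(y).
\end{align*}
This contradicts the second part of (\ref{e:jump}), since $0<a<1$.

\textbf{Conclusion.} The set $A$ satisfies the hypothesis of Lemma \ref{section}, so it is a cross-section, contrary to our assumption. Hence $a=1$, that is, $\mu^+_\nu=\mu_\nu$ for all $\nu$. Continuity follows from Proposition \ref{basic}(iii).
\end{proof}

\section{Unique ergodicity for discretized Anosov flows}\label{s:daf}

We first prove a criterion in which a topological property of one strong foliation gives the unique ergodicity of the other. We then draw its consequences.

\subsection{A general criterion}

\begin{theorem}\label{criterion}
Let $f$ be a discretized Anosov flow with transitive center flow. Assume that $W^s$ has a unique minimal set $A$, and that $A$ is not a cross-section. Then $W^u$ is uniquely ergodic.
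\end{theorem}

\begin{proof}
Let $\nu,\nu'\in\cT$, and let $a$ and $a'$ be the largest numbers such that
$$\Delta=\mu_\nu-a\mu_{\nu'}\ge0,\qquad \Delta'=\mu_{\nu'}-a'\mu_\nu\ge0 .$$
They are positive by Corollary \ref{zoom}(ii). By their maximality, Corollary \ref{zoom}(iii) applies to $(\Delta,\nu')$ and to $(\Delta',\nu)$. As $\|\nu_n\|$ and $\|\nu'_n\|$ are comparable, we obtain $z_n,z'_n\in M$ and $R_n\to+\infty$ with
$$\Delta_n(B^s(z_n,R_n))=o(\|\nu'_n\|),\qquad \Delta'_n(B^s(z'_n,R_n))=o(\|\nu'_n\|).$$
Along a subsequence, $z_n\to z$, $z'_n\to z'$, and the measures $\nu_n/\|\nu'_n\|$ and $\nu'_n/\|\nu'_n\|$ converge to elements $\omega$ and $\omega'$ of $\cT$.

Every $y\in W^s(z)$ is a limit of points $y_n\in W^s(z_n)$ with $d^s(y_n,z_n)$ bounded. By Proposition \ref{continuity},
$$b_\omega(y)-a\,b_{\omega'}(y)=\lim\frac{\Delta_n(\chi_{y_n})}{\|\nu'_n\|}=0 .$$
The functions $b_\omega$ and $b_{\omega'}$ are continuous, so $b_\omega=a\,b_{\omega'}$ on the closure of $W^s(z)$. In the same way, $b_{\omega'}=a'b_\omega$ on the closure of $W^s(z')$. Both closures contain $A$, and $b_\omega>0$, so $aa'=1$. The inequalities $\mu_\nu\ge a\mu_{\nu'}\ge aa'\mu_\nu$ are then equalities. Proposition \ref{basic}(iv) gives $\nu=a\nu'$.
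\end{proof}

The hypothesis holds in particular when $W^s$ is minimal. For the time-one map of a mixing Anosov flow, we recover the theorem of Bowen and Marcus.

\begin{proof}[Proof of Theorem \ref{A}]
The theorem of Guelman and Martinchich, applied to $f^{-1}$, says that $W^s$ has a unique minimal set. This set is not a cross-section, because $\varphi$ is not orbit equivalent to a suspension. So $W^u$ is uniquely ergodic by Theorem \ref{criterion}. Exchanging $f$ and $f^{-1}$ gives the result for $W^s$.
\end{proof}

When the unstable leaves have dimension one, we can return to the language of flows.

\begin{corollary}\label{flows}
Under the hypotheses of Theorem \ref{A}, every continuous flow whose orbits are the leaves of $W^u$ has a unique invariant Borel probability measure.
\end{corollary}

\begin{proof}
In each flow box, a finite invariant measure is the product of the time measure on the orbits with a measure on a transversal, and the latter measures are invariant by holonomy \cite{BS40}, \cite[Section 3.2]{BC21}. They determine the invariant measure, and they are unique up to a common factor by Theorem \ref{A}.
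\end{proof}

\subsection{Equidistribution of the unstable discs}

We keep the hypotheses of Theorem \ref{A}. Let $\nu$ and $\zeta$ be transverse measures for $W^u$ and $W^s$. By uniqueness, $f^*\zeta=D\zeta$ for some number $D$. We apply Section \ref{s:measures} to $f^{-1}$ and $\zeta$. It shows that $D>1$, and it gives a continuous family $\mu^u$ of measures on the unstable leaves such that
$$\mu^u(fP)=D\,\mu^u(P).$$
The measures of the unit balls are bounded above and below, so by this relation $\mu^u$ has full support in each leaf.

The local products of $\nu$ and $\mu^u$ in the foliation boxes of $W^u$ fit together into a finite measure on $M$. We normalize $\nu$ so that it is a probability measure $m^u$. Since $f^*\nu$ is proportional to $\nu$, the map $f$ multiplies $m^u$ by a constant, which has to be $1$. So $m^u$ is invariant and $f^*\nu=D^{-1}\nu$. Exchanging $f$ and $f^{-1}$, we obtain a second invariant probability measure $m^s$, with the same constant $D$.

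\begin{theorem}\label{equi}
For every unstable leaf $W$, every $\psi\in C_c(W)$ and every $g\in C(M)$,
$$\int_W\psi\cdot g\circ f^n\dd\mu^u\longrightarrow\int_W\psi\dd\mu^u\int_Mg\dd m^u\qquad\text{as }n\to+\infty.$$
In particular, $m^u$ is mixing.
\end{theorem}

\begin{proof}
We may assume that $\psi\ge0$. The left hand side is $\int w_ng\dd\mu^u$, where $w_n=D^{-n}\psi\circ f^{-n}$ is a function on $f^nW$. On each small center-stable plaque $\Sigma$ we consider the measure
$$\omega_n=\sum_{p\in\Sigma\cap f^nW}w_n(p)\,\delta_p .$$
For fixed $R$, the $R$-neighborhood of $\supp w_n$ in $f^nW$ has $\mu^u$-measure $O(D^n)$, because its image by $f^{-n}$ stays in a compact subset of $W$. The unit unstable balls centered on $\Sigma$ are disjoint, and their measures are bounded below. So this neighborhood meets $\Sigma$ in $O(D^n)$ points. Moreover, the oscillation of $w_n$ on unstable balls of radius $R$ is $o(D^{-n})$.

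It follows that the measures $\omega_n$ are bounded, and that any given holonomy preserves them up to an error that tends to $0$ in total variation. By Theorem \ref{A}, from every subsequence we can extract another one along which $\omega_n\to\kappa\nu$ on all plaques, for some $\kappa\ge0$.

Suppose that $g$ is supported in a small foliation box with transversal $\Sigma$, and let $G(p)$ be the integral of $g$ against $\mu^u$ on the plaque of $p\in\Sigma$. The function $G$ is continuous by Proposition \ref{continuity}. By the estimates above, along the subsequence,
$$\int w_ng\dd\mu^u=\int G\dd\omega_n+o(1)\longrightarrow\kappa\int G\dd\nu=\kappa\int g\dd m^u .$$
A partition of unity extends this to all $g$, and $g=1$ gives $\kappa=\int\psi\dd\mu^u$. So the whole sequence converges. Mixing follows by integrating over the plaques of a foliation box, with dominated convergence.
\end{proof}

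When both strong foliations are minimal, the measures of maximal entropy are studied in finer detail in \cite{BFT22} and \cite{CP22}. We record what Theorem \ref{A} gives without minimality. The deduction is the standard one of \cite{LY85,BFT22}.

\begin{corollary}
Under the hypotheses of Theorem \ref{A}, assume that $f$ is $C^2$. Then $h_{\rm top}(f)=\log D$, and the ergodic measures of maximal entropy are exactly $m^u$ and $m^s$, which may coincide.
\end{corollary}

\begin{proof}
Let $m$ be an ergodic measure. Let $\xi$ be an increasing generating measurable partition subordinate to $W^u$ \cite{LS82}, and put $h^u(m)=H_m(f^{-1}\xi\mid\xi)$. By \cite{LY85}, $h^u(m)\le h(m)$, with equality if the center exponent of $m$ is nonpositive. The function
$$q(x)=\frac{\mu^u((f^{-1}\xi)(x))}{\mu^u(\xi(x))}=D^{-1}\,\frac{\mu^u(\xi(fx))}{\mu^u(\xi(x))}$$
is at most $1$. A measurable coboundary that is bounded above has integral zero, so $-\int\log q\dd m=\log D$. By Jensen's inequality, $h^u(m)\le\log D$, with equality if and only if the conditional measures of $m$ on $\xi$ and the normalized restrictions of $\mu^u$ agree on the atoms of $f^{-1}\xi$. Iterating, this happens if and only if they are equal.

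In that case the same holds for the partitions $f^n\xi$, whose atoms exhaust almost every leaf. So $m$ is locally the product of $\mu^u$ and a transverse measure, and $m=m^u$ by Theorem \ref{A}. Conversely, $h(m^u)\ge h^u(m^u)=\log D$. If the center exponent of $m$ is nonnegative, we apply the same argument to $f^{-1}$. Thus every ergodic measure has entropy at most $\log D$, with equality exactly for $m^u$ and $m^s$.
\end{proof}

\section{Unique ergodicity on three-dimensional nilmanifolds}\label{s:nil}

Let now $f$ be a partially hyperbolic diffeomorphism of a compact three-dimensional nilmanifold $M\ne\TT^3$. Hammerlindl and Potrie proved that $f$ is dynamically coherent and leaf conjugate to an algebraic map \cite{HP14}. So the center leaves are the fibers of a continuous oriented circle bundle $\pi:M\to\TT^2$ with nonzero Euler number, and $\pi\circ f=L\circ\pi$ for a hyperbolic automorphism $L$. We replace $f$ by $f^2$, so that it preserves the orientation of the fibers and the stable eigenvalue $\lambda$ of $L$ is positive.

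The leaves of $W^{cs}$ are the preimages of the stable lines of $L$, and each stable leaf projects homeomorphically onto a stable line. The unit speed linear flow along these lines therefore lifts to a continuous flow $h_r$ along $W^s$. It maps fibers to fibers, and $f\circ h_r=h_{\lambda r}\circ f$.

The second part of the next lemma is a case of a result of \cite{GM22} on skew products. We include its short proof.

\begin{lemma}\label{euler}
Let $A$ and $A'$ be nonempty compact sets invariant by $h_r$. Then
\begin{enumerate}[label=(\roman*)]
\item $A$ contains pairs of distinct points that lie in a common fiber and are arbitrarily close;
\item $A\cap A'\neq\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two facts. First, the linear flow is minimal. So $\pi(A)=\pi(A')=\TT^2$, and an invariant upper semicontinuous function on $\TT^2$ is constant. Second, the pullback of the bundle to a finite cover of $\TT^2$ has nonzero Euler number, so it has no continuous section.

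If (i) fails, the number of points of $A$ in a fiber is finite, invariant and upper semicontinuous, hence constant. Then $A$ is a finite cover of $\TT^2$, over which the bundle has a section. This is impossible.

If (ii) fails, let $n(p)\ge1$ be the largest $n$ such that the fiber over $p$ contains $2n$ points in cyclic order which lie alternately in $A$ and in $A'$. Since $d(A,A')>0$, this function is finite and upper semicontinuous. It is invariant, so it is a constant $n$. Call \emph{gap} a component of the complement of $A\cup A'$ in a fiber, with one end in $A$ and the other in $A'$. Each fiber has $2n$ gaps.

Choose a point in each gap over $p$, and extend these points to local sections. Over the points near $p$, the sections avoid $A\cup A'$, and the $2n$ arcs between them alternately avoid $A'$ and $A$. Since $n(\cdot)$ is constant, each of these arcs still meets $A\cup A'$. So the sections run through the $2n$ gaps of every nearby fiber. Thus the set of gaps is a finite cover of $\TT^2$, on which there are local sections with values in the gaps. The gaps are open intervals, so a partition of unity gives a global section. This is again impossible.
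\end{proof}

We define $\cT$ as in Section \ref{s:construction}. The projection by $\pi$ of an element of $\cT$ is a transverse measure for the unstable linear foliation of $\TT^2$, hence a multiple of the length on the stable lines. We now write $\cT_1$ for the compact set of those $\nu$ whose projection is the length. The map $\cR\nu=\lambda^{-1}f^*\nu$ is a bijection of $\cT_1$.

Let $X\simeq M\times[0,1]$ be the compact space of positively oriented closed arcs in the fibers, from single points to full turns. Both $f$ and $h_r$ act on $X$. For $\nu\in\cT_1$ and $I\in X$, the measure
$$P\longmapsto\nu\Big(\bigcup_{r\in P}h_r(I)\Big)$$
on $\R$ is at most the Lebesgue measure, so it has a density $\rho_{\nu,I}$ with values in $[0,1]$. These densities satisfy
\begin{equation}\label{e:density}
\rho_{\nu,h_{r'}I}(r)=\rho_{\nu,I}(r+r'),\qquad \rho_{\cR^n\nu,f^{-n}I}(r)=\rho_{\nu,I}(\lambda^nr).
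\end{equation}
We put
$$s_\nu(I)=\int_{-1}^1(1-|r|)\,\rho_{\nu,I}(r)\dd r .$$
As in Lemma \ref{smooth} and Proposition \ref{basic}(iii), approximation of the indicator function of the strip by continuous functions shows that $s$ is upper semicontinuous on $\cT_1\times X$. If the arcs are replaced by their interiors, the same formula gives a lower semicontinuous function.

\begin{proposition}\label{nilcont}
Every $\nu\in\cT_1$ gives measure zero to each stable leaf. Consequently, $s$ is continuous on $\cT_1\times X$.
\end{proposition}

\begin{proof}
We regard the points of $M$ as degenerate arcs. Let $a$ be the supremum of $\|\rho_{\nu,x}\|_\infty$ over $\nu\in\cT_1$ and $x\in M$. For each $k$, one of these densities has a Lebesgue point at which its value exceeds $a-k^{-2}$. We move this point to $0$ and rescale by (\ref{e:density}), with $n$ large. This gives $\nu^k\in\cT_1$ and $x_k\in M$ such that
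$$\int_{-k}^k(a-\rho_{\nu^k,x_k})\dd r\le3/k .$$
The integrand is nonnegative, so $s_{\nu^k}(h_rx_k)\to a$ for each $r$. Let $(\nu,x)$ be an accumulation point of $(\nu^k,x_k)$. By upper semicontinuity, $s_\nu\ge a$ on the orbit of $x$, and then on its closure $A$.

By Lemma \ref{euler}(i), there are nondegenerate arcs $I_j$ with both ends in $A$ that converge to a point $y$. The stable leaves of the two ends are disjoint, so $s_\nu(I_j)\ge2a$. Upper semicontinuity gives $2a\le s_\nu(y)\le a$, and therefore $a=0$. In particular, $s$ does not change when the arcs are replaced by their interiors, so it is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\nu,\nu'\in\cT_1$, and put
$$a=\sup_{I\in X}\ \operatorname{ess\,sup}\,(\rho_{\nu,I}-\rho_{\nu',I})\in[0,1].$$
By (\ref{e:density}), this number does not change when we apply $\cR$ to both measures. Rescaling at Lebesgue points as above, we find integers $n_k$ and arcs $I_k$ with
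$$\int_{-k}^k\big(a-\rho_{\cR^{n_k}\nu,I_k}+\rho_{\cR^{n_k}\nu',I_k}\big)\dd r\le3/k .$$
Let $(\omega,\omega',I)$ be an accumulation point of $(\cR^{n_k}\nu,\cR^{n_k}\nu',I_k)$. By Proposition \ref{nilcont}, the function $G=s_\omega-s_{\omega'}$ is continuous and at most $a$ on $X$, and it equals $a$ on the closure $Y$ of the $h_r$-orbit of $I$. The same proposition shows that $G$ is additive under concatenation of arcs. It vanishes on full turns, because $\omega$ and $\omega'$ have the same projection to $\TT^2$.

The initial points of the arcs of $Y$ form a nonempty compact invariant set, and so do their final points. By Lemma \ref{euler}(ii), some arc of $Y$ ends where an arc of $Y$ begins. Their concatenation, from which we remove a full turn if necessary, is an element of $X$ on which $G=2a$. Hence $a=0$.

Exchanging $\nu$ and $\nu'$, we obtain $\rho_{\nu,I}=\rho_{\nu',I}$ for every arc $I$. The sets $\bigcup_{r\in P}h_r(I)$ generate the Borel sets of each leaf of $W^{cs}$, so $\nu=\nu'$. Thus $W^u$ is uniquely ergodic, and the same argument for $f^{-1}$ applies to $W^s$.
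\end{proof}

The proof of Corollary \ref{flows} carries over without change: on these nilmanifolds, every continuous parametrization of a strong foliation is a uniquely ergodic flow.

\end{document}
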